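\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}

\begin{document}

\title[zeta-determinants under contractions]{The zeta-determinant of the Dirichlet-to-Neumann operator under contractions and the Loewner energy of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 58J52; Secondary: 30C62, 57K10, 81T55}
\keywords{zeta-determinants, Dirichlet-to-Neumann operator, BFK-gluing formula, Casimir force, Loewner energy, knot energy}

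\begin{abstract}
We prove a monotonicity principle for the determinant of the Dirichlet-to-Neumann operator in the BFK-gluing formula. If any number of Dirichlet bodies of arbitrary shape in $\R^m$ are rearranged so that no distance increases, then their relative determinant and their Casimir energy do not increase. Among closed curves of given length, the circle is the unique minimizer of the zeta-determinant for every value of the parameter. The operator can also be defined for curves in $\R^N$. Its determinant then gives a M\"obius invariant energy which equals the Loewner energy for plane curves, vanishes only on circles, and has the same bounded sets as the M\"obius energy. In particular, only finitely many knot types occur below any level of this energy.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^m$, $m\ge2$, be the closure of a bounded open set with smooth boundary $Y$, and let $\Delta=-\sum_j\partial_j^2$. For $\lambda>0$ and $\varphi\in C^\infty(Y)$, there is a unique bounded continuous function $u$ on $\R^m$ such that
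\begin{equation*}
(\Delta+\lambda)u=0\quad\text{on }\R^m\setminus Y,\qquad u|_Y=\varphi .
\end{equation*}
We write $u_+$ and $u_-$ for its restrictions to $K$ and to the complement of $K$, and $\nu$ for the unit normal pointing out of $K$.

\begin{definition}\label{D:1.1}
The two-sided Dirichlet-to-Neumann operator of $Y$ is
\[
R_Y(\lambda):C^\infty(Y)\to C^\infty(Y),\qquad R_Y(\lambda)\varphi=\partial_\nu u_+-\partial_\nu u_- .
\]
\end{definition}

\noindent
This is an elliptic pseudodifferential operator of order $1$, and the Dirichlet principle gives
\begin{equation}\label{E:1.1}
\langle R_Y(\lambda)\varphi,\varphi\rangle_Y=\min\Big\{\int_{\R^m}\big(|\nabla v|^2+\lambda|v|^2\big)\,dx\ :\ v|_Y=\varphi\Big\}.
\end{equation}
Its inverse is the integral operator on $Y$ with kernel $G_\lambda(|x-y|)$, where
\begin{equation}\label{E:1.2}
G_\lambda(r)=\int_0^\infty e^{-\lambda t}p_t(r)\,dt,\qquad p_t(r)=(4\pi t)^{-m/2}e^{-r^2/4t}.
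\end{equation}
If $Y$ is a Jordan curve in $\R^2$, then Definition \ref{D:1.1} and (\ref{E:1.1}) also make sense for $\lambda=0$. The kernel of $R_Y(0)$ consists of the constants. On functions of mean zero its inverse is given, up to adding a constant, by the integral kernel $-\frac1{2\pi}\ln|x-y|$.

For a nonnegative elliptic operator $P$, we let $\zeta_P(z)$ be the meromorphic continuation of the sum of the $(-z)$-th powers of the positive eigenvalues, and we put $\Det P=e^{-\zeta_P'(0)}$. We write $\Det^*P$ when we want to stress that a kernel has been omitted, and $\det$ for Fredholm determinants.

The gluing formula of Burghelea, Friedlander and Kappeler \cite{BFK} (see also \cite{Ca}) says that $\ln\Det R_Y(\lambda)$ is, up to a locally computable polynomial, the amount by which $\ln\Det(\Delta+\lambda)$ drops when a Dirichlet condition is imposed on $Y$. Kirsten and Lee \cite{KL} studied the one-sided version of this formula on differential forms. They computed its local terms in dimensions $2$ and $3$ and recovered the conformal invariant of Guillarmou and Guillop\'e \cite{GG}. That invariant has since been applied to isospectral compactness \cite{JW}.

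These formulas leave open how the nonlocal term $\Det R_Y(\lambda)$ depends on the shape of $Y$. There are two well known reasons to ask. When $Y$ has several components, this term gives the Casimir interaction between them \cite{HSW}. Kenneth and Klich \cite{KK} and Bachas \cite{Ba} proved that a body and its mirror image attract each other. For two Dirichlet bodies separated by a plane, attraction was asserted by Schaden \cite{Sc} on the basis of a random walk representation. When $Y$ is a plane curve and $\lambda=0$, Wang \cite{Wa} proved that the same term gives the Loewner energy. The usual definitions of that energy rely on conformal maps of the plane. On the other hand, Bishop \cite{Bi} showed that the curves of finite Loewner energy, the Weil--Petersson curves, are exactly those of finite M\"obius energy, and this condition is meaningful in every dimension.

In this paper we show that $\Det R_Y(\lambda)$ is monotone with respect to the distances between the points of $Y$. In Section 2 we consider bodies $K_1,\dots,K_n$ with boundaries $Y_1,\dots,Y_n$. We prove that their relative determinant
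\[
\sum_{j=1}^n\ln\Det R_{Y_j}(\lambda)-\ln\Det R_Y(\lambda)
\]
cannot increase if the bodies are moved rigidly to new positions in which no distance is larger (Theorem \ref{T:2.3}). No symmetry or convexity is assumed, and the two configurations need not be joined by a contracting motion. The hypothesis is thus of the same kind as in the Kneser--Poulsen conjecture for volumes \cite{BC}. It follows that the scalar Dirichlet Casimir force is attractive for any number of bodies (Corollary \ref{C:2.4}).

In Section 3 we define $R_\gamma(\lambda)$ for a closed curve $\gamma\subset\R^N$ and show that the circle uniquely minimizes its determinant at fixed length (Theorem \ref{T:3.3}). In Sections 4 and 5 we study
\[
I(\gamma)=12\ln\frac{2\Det^*R_\gamma(0)}{\ell(\gamma)},
\]
where $\ell(\gamma)$ is the length. We prove that $I$ is a M\"obius invariant extension of the Loewner energy to all dimensions which vanishes only on circles (Theorem \ref{T:4.2}). We also prove that a family of curves has bounded $I$ if and only if it has bounded M\"obius energy (Theorem \ref{T:5.4}). Hence the Loewner energy extends to a knot energy.

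The proofs combine the concavity of $\ln\det$ with the maximum principle. For finite matrices this combination is familiar in statistics, in connection with inverses of $M$-matrices \cite{LUZ}. The analogous monotonicity of capacity is classical \cite{La}. Our averaging over chords goes back to \cite{Lu,ACF} and was applied to ground states in \cite{EHL}. Since the maximum principle is essential, we treat only functions and obtain no result for forms of positive degree.

\section{Relation between the relative determinant and the distances between bodies}

Let $K_1,\dots,K_n\subset\R^m$ be pairwise disjoint, each being the closure of a bounded open set with smooth boundary $Y_j$. We put $K=\bigcup K_j$ and $Y=\bigcup Y_j$. We denote by $p_t^K(x,y)$ the Dirichlet heat kernel of $\R^m\setminus K$, extended by zero. The relative heat trace and the logarithm of the relative determinant are
\begin{align}
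\Theta(t)&=\int_{\R^m}\Big\{p_t^K(x,x)-\sum_{j=1}^np_t^{K_j}(x,x)+(n-1)p_t(0)\Big\}\,dx,\label{E:2.1}\\
\Xi(\lambda)&=-\int_0^\infty e^{-\lambda t}\,\Theta(t)\,\frac{dt}t,\qquad\lambda>0.\label{E:2.2}
\end{align}
When $\R^m\setminus K$ is connected, the gluing formula of \cite{HSW} identifies $\Xi$ with a determinant on the boundary:
\begin{equation}\label{E:2.3}
\Xi(\lambda)=\ln\det\Big(R_Y(\lambda)^{-1}\bigoplus_jR_{Y_j}(\lambda)\Big)=\sum_j\ln\Det R_{Y_j}(\lambda)-\ln\Det R_Y(\lambda).
\end{equation}
Our arguments work directly with (\ref{E:2.2}).

For a function $\phi$ of a loop $\omega$, we write
\[
\langle\phi\rangle_t=p_t(0)\int_{\R^m}\mathbb E_{x,t}\,\phi\;dx,
\]
where $\mathbb E_{x,t}$ is the expectation for the Brownian loop of duration $t$ based at $x$, with generator $-\Delta$. Let $T_j$ be the time that the loop spends in $K_j$, and let $\mathcal N$ be the number of bodies that it meets. Since the boundaries are smooth, $T_j>0$ for almost every loop meeting $K_j$. The Feynman--Kac formula gives
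\[
\Theta(t)=\big\langle(\mathcal N-1)_+\big\rangle_t .
\]
The translations of a loop $\omega$ that meet $K$ form a set of volume at most $C(1+\diam\omega)^m$. Moreover, $\mathcal N\ge2$ forces $\diam\omega\ge\min_{i\ne j}\dist(K_i,K_j)$. Hence
\begin{equation}\label{E:2.4}
\langle1_{\{\mathcal N\ge2\}}\rangle_t\ \text{ is bounded on $(0,\infty)$ and is $O(t^\infty)$ as $t\to0$.}
\end{equation}
In particular, (\ref{E:2.2}) converges.

We approximate the Dirichlet condition by the potential $\beta1_K$. Let $B$ be the operator on $L^2(K)=\bigoplus L^2(K_j)$ with kernel $G_\lambda(|x-y|)$, and let $B_0$ be its block diagonal part. Both are nonnegative with norm at most $1/\lambda$. The difference $B-B_0$ has a smooth kernel and is of trace class. For $\beta>0$ we put
\begin{gather*}
A=1+\beta B,\qquad A_0=1+\beta B_0,\qquad\Xi_\beta(\lambda)=\ln\det(A_0^{-1}A),\\
\Theta_\beta(t)=\Big\langle\prod_je^{-\beta T_j}-\sum_je^{-\beta T_j}+n-1\Big\rangle_t .
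\end{gather*}

\begin{lemma}\label{L:2.1}
We have $\Xi_\beta(\lambda)=-\int_0^\infty e^{-\lambda t}\Theta_\beta(t)\,dt/t$. As $\beta\to\infty$, $\Theta_\beta(t)\to\Theta(t)$ and $\Xi_\beta(\lambda)\to\Xi(\lambda)$.
\end{lemma}

\begin{proof}
The integrand of $\Theta_\beta$ vanishes unless $\mathcal N\ge2$. By (\ref{E:2.4}), the exponentials of both sides of the first assertion are holomorphic for $\operatorname{Re}\beta>-\lambda$. It therefore suffices to compare Taylor series at $\beta=0$.

The trace of $B^k-B_0^k$ is the integral of $\prod_{i=1}^kG_\lambda(|x_i-x_{i+1}|)$, with $x_{k+1}=x_1$, over all $(x_1,\dots,x_k)\in K^k$ that do not lie in a single body. We expand $(\sum T_j)^k-\sum T_j^k$ as an integral over $k$ ordered times and use the Markov property. Let $\tau_1,\dots,\tau_k$ be the gaps between these times around the loop. Integration over the position of the base point contributes one factor $\tau_k$, which may be replaced by $t/k$ by cyclic symmetry. This gives
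\[
\int_0^\infty e^{-\lambda t}\Big\langle\Big(\sum_jT_j\Big)^k-\sum_jT_j^k\Big\rangle_t\frac{dt}t=(k-1)!\,\Tr(B^k-B_0^k).
\]
Multiplying by $(-1)^{k+1}\beta^k/k!$ and summing over $k$ proves the identity for $|\beta|<\lambda$. The limits follow by dominated convergence.
\end{proof}

Throughout the paper we use the function
\[
h(x)=x-\ln(1+x),\qquad x>-1,
\]
which is positive for $x\neq0$. If $X>-1$ is self-adjoint and of trace class, then
\begin{equation}\label{E:2.5}
\ln\det(1+X)=\Tr X-\Tr h(X).
\end{equation}
The sign of the term $\Tr X$ will come from the next lemma. Let $G^\beta(x,y)$ be the kernel of $(\Delta+\beta1_K+\lambda)^{-1}$. By the Feynman--Kac formula, it is the Laplace transform in $\lambda$ of a nonnegative heat kernel, and $0\le G^\beta(x,y)\le G_\lambda(|x-y|)$.

\begin{lemma}\label{L:2.2}
Let $\delta$ be an operator on $L^2(K)$ whose kernel is smooth and vanishes on each $K_j\times K_j$. Then
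\[
\Tr(A^{-1}\delta)=-\beta\int_K\int_KG^\beta(x,y)\,\delta(y,x)\,dx\,dy .
\]
\end{lemma}

\begin{proof}
The resolvent identity gives $A^{-1}=1-\beta1_K(\Delta+\beta1_K+\lambda)^{-1}1_K$. Since $\delta$ has no diagonal blocks, $\Tr\delta=0$, and only the off-diagonal blocks of $G^\beta$ contribute to the remaining trace. These blocks have bounded kernels, so the trace is the stated integral.
\end{proof}

Let $g_1,\dots,g_n$ be isometries of $\R^m$ for which the bodies $K_j'=g_jK_j$ are pairwise disjoint. We call $(K_j')$ a {\it contraction} of $(K_j)$ if
\begin{equation}\label{E:2.6}
|g_ix-g_jy|\le|x-y|\qquad\text{for all }x\in K_i,\ y\in K_j\text{ and all }i,j.
\end{equation}
Objects belonging to $(K_j')$ will carry a prime.

\begin{theorem}\label{T:2.3}
{\rm(1)} If $(K_j')$ is a contraction of $(K_j)$, then
\[
\Xi'(\lambda)\le\Xi(\lambda)\qquad\text{for every }\lambda>0.
\]
The inequality is strict unless equality holds identically in {\rm(\ref{E:2.6})}.

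\noindent{\rm(2)} Suppose in addition that the two configurations are joined by a $C^1$ family of isometries $g_j(\tau)$, $0\le\tau\le1$, along which the bodies remain disjoint and every distance $|g_i(\tau)x-g_j(\tau)y|$ is nonincreasing. Then $\Theta'(t)\ge\Theta(t)$ for every $t>0$.
\end{theorem}

\begin{proof}
(1) We identify $L^2(K')$ with $L^2(K)$ by means of the $g_j$. Then $A_0'=A_0$ and $A'=A+\beta\delta$, where
\[
\delta(x,y)=G_\lambda(|g_ix-g_jy|)-G_\lambda(|x-y|),\qquad x\in K_i,\ y\in K_j,\ i\neq j,
\]
and $\delta=0$ on the diagonal blocks. Since $G_\lambda$ is decreasing, $\delta(x,y)\ge0$. We put $X=\beta A^{-1/2}\delta A^{-1/2}$. Then $1+X=A^{-1/2}A'A^{-1/2}>0$, and $\Tr X\le0$ by Lemma \ref{L:2.2}. Hence (\ref{E:2.5}) gives
\begin{equation}\label{E:2.7}
\Xi'_\beta(\lambda)-\Xi_\beta(\lambda)=\ln\det(1+X)\le-\Tr h(X)\le0 .
\end{equation}
Letting $\beta\to\infty$ proves the inequality.

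If (\ref{E:2.6}) is strict somewhere, then $\iint\delta>0$. Testing with the constant function, we see that for $\beta\ge1$ the largest eigenvalue of $X$ is at least
\[
\frac{\beta\iint\delta}{|K|+\beta\iint G_\lambda}\ \ge\ \frac{\iint\delta}{|K|+\iint G_\lambda}\ =:\ \epsilon>0 .
\]
Then (\ref{E:2.7}) yields $\Xi'(\lambda)-\Xi(\lambda)\le-h(\epsilon)<0$.

(2) We write $r=|g_i(\tau)x-g_j(\tau)y|$ and use a dot for the derivative in $\tau$. The family $A$ is $C^1$ in trace norm. By Lemma \ref{L:2.2}, applied to the configuration at time $\tau$,
\[
-\dot\Xi_\beta(\lambda)=\beta^2\sum_{i\ne j}\int_{K_i}\int_{K_j}G^\beta\big(g_i(\tau)x,g_j(\tau)y\big)\Big(\int_0^\infty e^{-\lambda t}\,\frac{-r\dot r}{2t}\,p_t(r)\,dt\Big)\,dy\,dx .
\]
Both factors in the integrand are Laplace transforms of nonnegative functions, and hence so is their product. Integrating over $\tau$, we find that $\Xi_\beta-\Xi_\beta'$ is the Laplace transform of a nonnegative function. By Lemma \ref{L:2.1} it is also the Laplace transform of the continuous function $(\Theta_\beta'-\Theta_\beta)/t$. Thus $\Theta'_\beta\ge\Theta_\beta$, and we let $\beta\to\infty$.
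\end{proof}

For a scalar field of mass $\mu$, the Casimir interaction energy and the free energy at temperature $T>0$ are
\[
E_0=\frac1{2\pi}\int_0^\infty\Xi(\mu^2+s^2)\,ds,\qquad E_T=\frac T2\sum_{j\in\mathbb Z}\Xi\big(\mu^2+(2\pi jT)^2\big).
\]
By (\ref{E:2.4}), the first is finite for $\mu\ge0$ and the second for $\mu>0$. Theorem \ref{T:2.3} applies to both.

For example, let $q_1,\dots,q_n$ be distinct points, and suppose that $K_j$ lies in the Voronoi cell of $q_j$, the set of points at least as close to $q_j$ as to any other $q_i$. Then $(x-y)\cdot(q_i-q_j)\ge0$ for $x\in K_i$ and $y\in K_j$. For $i\neq j$, the distance $|x+aq_i-y-aq_j|$ is therefore strictly increasing in $a\ge0$. This gives the following result.

\begin{corollary}\label{C:2.4}
The energies $E_0$ and $E_T$ do not increase under contractions. If $n\geq2$ and each $K_j$ lies in the Voronoi cell of $q_j$, then the energies of the bodies $K_j+aq_j$ are strictly increasing in $a\ge0$. In particular, two Dirichlet bodies of any shape that are separated by a hyperplane attract each other in the direction normal to it.
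\end{corollary}

\noindent{\it Remark} : The proof gives the same conclusions for the penetrable bodies $\beta1_K$. We do not know whether part (2) of Theorem \ref{T:2.3} holds for contractions that cannot be realized by a monotone motion.

\section{The zeta-determinant of $R_\gamma(\lambda)$ for a closed curve}

From now on, a {\it curve} means a smooth embedded closed curve $\gamma$ in $\R^N$ for some $N\ge2$, parametrized by arclength unless stated otherwise. A curve does not separate $\R^N$ when $N\ge3$. However, the inverse of the operator in Definition \ref{D:1.1} depends only on the lengths of the chords, and we take this as a definition.

For $\lambda>0$, let $k_\lambda$ be the function (\ref{E:1.2}) with $m=2$, whatever the value of $N$. We also put $k_0(r)=-\frac1{2\pi}\ln r$. Let $S_\gamma(\lambda)$ be the operator with kernel $k_\lambda(|\gamma(s)-\gamma(t)|)$. It acts on $L^2(\gamma)$ if $\lambda>0$, and it is compressed to the functions of mean zero if $\lambda=0$.

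Let $\mu_f$ be the measure $f\,ds$ on $\gamma$. Then
\begin{equation}\label{E:3.1}
\langle S_\gamma(\lambda)f,f\rangle=\int_0^\infty\frac{e^{-\lambda\tau}}{4\pi\tau}\iint e^{-|x-y|^2/4\tau}\,d\mu_f(x)\,d\overline{\mu_f}(y)\,d\tau .
\end{equation}
For $\lambda=0$ this uses $\int f\,ds=0$. Taking Fourier transforms in $\R^N$, we see that $S_\gamma(\lambda)$ is strictly positive, and that
\begin{equation}\label{E:3.2}
\langle S_\gamma(0)f,f\rangle=c_N\int_{\R^N}|\widehat{\mu_f}(\xi)|^2\,|\xi|^{-N}\,d\xi,\qquad c_N>0 .
\end{equation}

After rescaling, we may suppose that $\gamma$ is parametrized by $\T=\R/2\pi\mathbb Z$. We denote the unit circle by $\gamma_0$ and put
\begin{equation}\label{E:3.3}
d(s,t)=|e^{is}-e^{it}|,\qquad F(s,t)=\ln\frac{d(s,t)}{|\gamma(s)-\gamma(t)|}.
\end{equation}
The function $F$ is smooth on $\T^2$ and vanishes to second order on the diagonal. We recall that
\[
k_\lambda(r)=-\tfrac1{2\pi}I_0(\sqrt\lambda\,r)\ln r+(\text{an entire function of }r^2),
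\]
where $I_0$ is the modified Bessel function. Hence, for two curves $\gamma$ and $\tilde\gamma$ of length $2\pi$, the kernel
\begin{equation}\label{E:3.4}
\delta(s,t)=k_\lambda(|\tilde\gamma(s)-\tilde\gamma(t)|)-k_\lambda(|\gamma(s)-\gamma(t)|)
\end{equation}
is the sum of a smooth function and a smooth multiple of $d^4\ln d$, and $\delta(s,s)=0$. It defines a pseudodifferential operator of order $-5$, which is smoothing if $\lambda=0$. In particular, $S_\gamma(\lambda)$ is elliptic of order $-1$, as it is for the circle.

\begin{definition}\label{D:3.1}
We put $R_\gamma(\lambda)=S_\gamma(\lambda)^{-1}$. If $\lambda=0$, we extend this operator by zero on the constants.
\end{definition}

\noindent
For a plane curve this agrees with Definition \ref{D:1.1}. For the unit circle, $R_{\gamma_0}(0)=2|D|$, where $D=-i\partial_s$.

\begin{lemma}\label{L:3.2}
Let $\gamma$ and $\tilde\gamma$ have length $2\pi$, and let $\lambda\ge0$. Put $R=R_\gamma(\lambda)$ and $X=R^{1/2}\delta R^{1/2}$. Then $X>-1$, and
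\begin{gather}
\ln\Det R_{\tilde\gamma}(\lambda)-\ln\Det R_\gamma(\lambda)=-\Tr X+\Tr h(X),\label{E:3.5}\\
-\Tr X=\lim_{\tau\to0^+}\frac1\tau\iint e^{-\tau R}(s,t)\,\delta(t,s)\,ds\,dt .\label{E:3.6}
\end{gather}
If $\gamma$ is a plane curve, then $e^{-\tau R}(s,t)\ge0$.
\end{lemma}

\begin{proof}
When $\lambda=0$ we work on functions of mean zero. We have $1+X=R^{1/2}S_{\tilde\gamma}R^{1/2}>0$. For $0\le u\le1$, the operators $R_u=((1-u)S_\gamma+uS_{\tilde\gamma})^{-1}$ are positive and elliptic, and $\dot R_uR_u^{-1}=-R_u\delta$ has order $-4$. Thus $\partial_u\zeta_{R_u}(z)=z\Tr(R_u\delta R_u^{-z})$, where the trace is holomorphic near $z=0$. It follows that
\[
\partial_u\ln\Det R_u=-\Tr(R_u\delta)=-\partial_u\ln\det(1+uX).
\]
Together with (\ref{E:2.5}), this gives (\ref{E:3.5}).

Next, $\tau^{-1}(1-e^{-\tau R})=\phi_\tau(R)R$, where the operators $\phi_\tau(R)$ are contractions converging strongly to the identity. Since $R\delta$ is of trace class,
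\[
\Tr X=\Tr(R\delta)=\lim_{\tau\to0^+}\tau^{-1}\Tr\big((1-e^{-\tau R})\delta\big)
\]
on $L^2(\T)$. Now $\Tr\delta=\int\delta(s,s)\,ds=0$, which proves (\ref{E:3.6}).

For a plane curve, (\ref{E:1.1}) shows that replacing a real function $\varphi$ by $|\varphi|$ does not increase the quadratic form of $R$. By the Beurling--Deny criterion, $e^{-\tau R}$ preserves positivity.
\end{proof}

If $\gamma$ is planar and the chords of $\tilde\gamma$ are no longer than those of $\gamma$, then $\delta\ge0$, so both terms in (\ref{E:3.5}) are nonnegative.

When $\gamma=\gamma_0$, a weaker condition is enough. In this case $e^{-\tau R}(s,t)$ depends only on $s-t$. So $-\Tr X\ge0$ as soon as
\begin{equation}\label{E:3.7}
\int_\T\delta(s+u,s)\,ds\ge0\qquad\text{for every }u.
\end{equation}
We check that (\ref{E:3.7}) holds for every $\tilde\gamma$. Write $\tilde\gamma=\sum c_ne^{ins}$, so that $\sum n^2|c_n|^2=1$. Since $|\sin n\theta|\le|n|\,|\sin\theta|$, we obtain the chord inequality of \cite{Lu}:
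\[
\frac1{2\pi}\int_\T|\tilde\gamma(s+u)-\tilde\gamma(s)|^2ds=\sum_n4|c_n|^2\sin^2\frac{nu}2\le4\sin^2\frac u2 .
\]
The function $k_\lambda(r)$ is a convex decreasing function of $r^2$, so (\ref{E:3.7}) follows from Jensen's inequality.

In both situations, (\ref{E:3.5}) can vanish only if $X=0$. For $\lambda>0$ this means $\delta=0$. For $\lambda=0$ it means $\delta(s,t)=a(s)+a(t)$, and $\delta(s,s)=0$ again gives $\delta=0$. Then corresponding chords have equal lengths and the curves are congruent. We have proved the following result.

\begin{theorem}\label{T:3.3}
Let $\lambda\ge0$, and let $\tilde\gamma\subset\R^N$ be a curve.

\noindent{\rm(1)} If $\gamma$ is a plane curve of the same length and $|\tilde\gamma(s)-\tilde\gamma(t)|\le|\gamma(s)-\gamma(t)|$ for all $s,t$, then
\[
\Det R_{\tilde\gamma}(\lambda)\ge\Det R_\gamma(\lambda).
\]
\noindent{\rm(2)} If $\gamma$ is a circle of the same length as $\tilde\gamma$, the same inequality holds with no condition on the chords.

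In both cases equality holds only if $\tilde\gamma$ is congruent to $\gamma$.
\end{theorem}

\section{The invariant $I(\gamma)$ and the Loewner energy}

In this section and the next we take $\lambda=0$ and omit it from the notation. For a curve $\gamma\subset\R^N$ of length $\ell(\gamma)$, we define
\begin{equation}\label{E:4.1}
I(\gamma)=12\ln\frac{2\Det^*R_\gamma}{\ell(\gamma)} .
\end{equation}
Since $\zeta_{2|D|}(z)=2^{1-z}\zeta_{\rm Riem}(z)$, we have $\Det^*R_{\gamma_0}=\pi$ and $I(\gamma_0)=0$.

Wang's theorem \cite{Wa} states that the Loewner energy of a smooth Jordan curve $\gamma$ in the plane equals $12\mathcal H(\gamma)-12\mathcal H(\gamma_0)$, where $\mathcal H(\gamma)=\ln\Det^*R_\gamma-\ln\ell(\gamma)$ and $R_\gamma$ is the operator of Definition \ref{D:1.1}. Thus (\ref{E:4.1}) is the Loewner energy when $N=2$.

To study M\"obius transformations, we replace $ds$ by $\rho\,ds$, where $\rho$ is a smooth positive function on $\gamma$. The operator $\rho^{-1}R_\gamma$ is self-adjoint on $L^2(\rho\,ds)$. It inverts the logarithmic kernel, integrated against $\rho\,ds$, on the functions of mean zero for that measure. The next lemma is proved by the variation used in \cite{GG} for surfaces.

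\begin{lemma}\label{L:4.1}
The quotient $\Det^*(\rho^{-1}R_\gamma)\big/\int_\gamma\rho\,ds$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
We put $\rho_u=e^{uf}$, $R_u=\rho_u^{-1}R_\gamma$ and $\ell_u=\int\rho_u\,ds$. Let $\sigma$ be the parameter with $d\sigma=\rho_u\,ds$. In this parameter, $\ln|\gamma(\sigma)-\gamma(\sigma')|$ differs by a smooth function from the logarithmic kernel of a circle of length $\ell_u$. Hence $R_u-2|D_\sigma|$ is smoothing.

We define the complex powers of both operators to be zero on the constants. Then $R_u^{-z}-(2|D_\sigma|)^{-z}$ is a holomorphic family of smoothing operators that vanishes at $z=0$. Since $\partial_uR_u=-fR_u$, we have $\partial_u\zeta_{R_u}(z)=z\Tr(fR_u^{-z})$. Therefore
\[
\partial_u\ln\Det^*R_u=-\Tr\big(f\,(2|D_\sigma|)^{-z}\big)\big|_{z=0}=-2\zeta_{\rm Riem}(0)\,\frac1{\ell_u}\int f\,d\sigma=\partial_u\ln\ell_u .\qedhere
\]
\end{proof}

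Let $\Psi$ be a M\"obius transformation of $\R^N$ that sends no point of $\gamma$ to infinity, and let $\rho$ be its conformal factor. Then
\[
\ln|\Psi(x)-\Psi(y)|=\ln|x-y|+\tfrac12\ln\rho(x)+\tfrac12\ln\rho(y).
\]
The last two terms do not contribute to the energy of a measure of total mass zero. So $\Psi$ identifies $R_{\Psi(\gamma)}$ with $\rho^{-1}R_\gamma$, and $\ell(\Psi(\gamma))=\int\rho\,ds$. Lemma \ref{L:4.1} now shows that $I(\Psi(\gamma))=I(\gamma)$.

In particular, we may assume that $\ell(\gamma)=2\pi$. We apply Lemma \ref{L:3.2} to the pair $\gamma_0$, $\gamma$. Here $\delta=F/2\pi$ with $F$ as in (\ref{E:3.3}), so that
\begin{equation}\label{E:4.2}
X=\frac1\pi\,|D|^{1/2}F\,|D|^{1/2}.
\end{equation}
Off the diagonal, the kernel of $|D|$ is $-1/(\pi d^2)$. Since $F$ vanishes to second order on the diagonal, $-\Tr X=\pi^{-2}\iint F\,d^{-2}$. This number is nonnegative by (\ref{E:3.7}). Combining these facts with Theorem \ref{T:3.3}, we obtain the following result.

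\begin{theorem}\label{T:4.2}
The functional $I$ on curves in $\R^N$, $N\ge2$, has the following properties.

\noindent{\rm(1)} It is invariant under M\"obius transformations and equals the Loewner energy on plane curves.

\noindent{\rm(2)} If $\ell(\gamma)=2\pi$, then
\begin{equation}\label{E:4.3}
\frac{I(\gamma)}{12}=-\ln\det(1+X)=\frac1{\pi^2}\iint\frac{F(s,t)}{d(s,t)^2}\,ds\,dt+\Tr h(X),
\end{equation}
and both terms on the right are nonnegative.

\noindent{\rm(3)} $I(\gamma)\ge0$, with equality only for circles.

\noindent{\rm(4)} If $\gamma$ is a plane curve, and $\tilde\gamma$ has the same length and no longer chords, then $I(\tilde\gamma)\ge I(\gamma)$.
\end{theorem}

\noindent{\it Example} : Let $p$, $q$ be coprime positive integers, and let $a,b>0$ satisfy $a^2p^2+b^2q^2=1$. We consider the torus knot $\gamma(s)=(ae^{ips},be^{iqs})$, which lies on a three-sphere in $\R^4$. With $u=s-t$, the function $e^{-2F}$ is a positive even trigonometric polynomial. It therefore factors as
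\[
\frac{a^2\sin^2(pu/2)+b^2\sin^2(qu/2)}{\sin^2(u/2)}=C\prod_j|1-z_je^{iu}|^2,\qquad|z_j|<1,
\]
where the family $(z_j)$ is invariant under conjugation. Then $Xe^{ins}=\big(\sum_jz_j^{|n|}\big)e^{ins}$ for $n\ne0$, and
\[
I(\gamma)=-24\sum_{n=1}^\infty\ln\Big(1+\sum_jz_j^n\Big).
\]
By M\"obius invariance, this is also the energy of any stereographic image of $\gamma$ that is a closed curve in $\R^3$. For $(p,q)=(1,2)$ there is a single root $-r$, where $r/(1+r^2)=b^2/(a^2+2b^2)$. Euler's product identity then gives $I(\gamma)=24\sum_{n\ \rm odd}\ln(1+r^n)$. This tends to zero as $b\to0$, and to infinity as $\gamma$ approaches a doubly covered circle.

\section{Relation between $I(\gamma)$ and the M\"obius energy}

We continue to assume that $\ell(\gamma)=2\pi$. Let $\varrho(s,t)\le\pi$ be the distance on $\T$, so that $\frac2\pi\varrho\le d\le\varrho$. The M\"obius energy of O'Hara \cite{Oh} and Freedman, He and Wang \cite{FHW} is
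\[
E(\gamma)=\iint\Big(\frac1{|\gamma(s)-\gamma(t)|^2}-\frac1{\varrho(s,t)^2}\Big)ds\,dt .
\]
We put
\[
\Phi(s,t)=\ln\frac{\varrho(s,t)}{|\gamma(s)-\gamma(t)|}\ge0,\qquad\Lambda=\max\Phi,\qquad\mathcal A=\iint\frac\Phi{\varrho^2}\,ds\,dt .
\]
Thus $e^\Lambda$ is the chord-arc constant of $\gamma$. Since $E=\iint(e^{2\Phi}-1)\varrho^{-2}$, we have
\begin{equation}\label{E:5.1}
2\mathcal A\le E(\gamma)\le2e^{2\Lambda}\mathcal A .
\end{equation}
The difference $\Phi-F=\ln(\varrho/d)$ is a fixed nonnegative Lipschitz function of size $O(\varrho^2)$. Hence (\ref{E:4.3}) gives
\begin{equation}\label{E:5.2}
\mathcal A\le\frac{\pi^2}{12}\,I(\gamma)+C,\qquad\iint\frac F{d^2}\le\frac{\pi^2}4\,\mathcal A ,
\end{equation}
where $C$ denotes an absolute constant. We first show that the term $\Tr h(X)$ prevents distant parts of the curve from approaching each other.

\begin{lemma}\label{L:5.1}
We have $\Lambda\le\frac12(5+\mathcal A)\,e^{1+I(\gamma)/12}$ and $\Lambda\le E(\gamma)+C$.
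\end{lemma}

\begin{proof}
We may assume that $\Lambda\ge\ln2$. Let the maximum of $\Phi$ be attained at $(s_0,t_0)$. We put $\varrho_0=\varrho(s_0,t_0)$ and $\epsilon=|\gamma(s_0)-\gamma(t_0)|=e^{-\Lambda}\varrho_0$. The arcs $J_1$, $J_2$ of length $\epsilon$ centered at $s_0$, $t_0$ are disjoint, and $f=\epsilon^{-1}(1_{J_1}-1_{J_2})$ has mean zero.

The mean of $-\ln\varrho$ over $J_i\times J_i$ is $\frac32-\ln\epsilon$. The two means of $\Phi$ over these squares add up to at most $\mathcal A$, because $\varrho\le\epsilon$ there. On $J_1\times J_2$ we have $|\gamma(s)-\gamma(t)|\le2\epsilon$ and $d\ge\varrho_0/\pi$. Consequently,
\begin{align*}
2\pi\langle S_\gamma f,f\rangle&\le3-2\ln\epsilon+\mathcal A+2\ln(2\epsilon)\le5+\mathcal A,\\
2\pi\langle S_{\gamma_0}f,f\rangle&\ge3-2\ln\epsilon+2\ln(\varrho_0/\pi)\ge2\Lambda .
\end{align*}
Since $S_\gamma=S_{\gamma_0}^{1/2}(1+X)S_{\gamma_0}^{1/2}$, the infimum $x$ of the spectrum of $X$ satisfies $1+x\le(5+\mathcal A)/2\Lambda$. On the other hand, (\ref{E:4.3}) gives
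\[
-1-\ln(1+x)\le h(x)\le I(\gamma)/12 .
\]
This proves the first bound.

For the second, we restrict the integral defining $E$ to $s=s_0+a$ and $t=t_0+b$ with $0\le a,b\le\varrho_0/4$. There $|\gamma(s)-\gamma(t)|\le\epsilon+a+b$ and $\varrho\ge\varrho_0/2$. Integration gives $E\ge\ln(\varrho_0/\epsilon)-C$.
\end{proof}

To bound $I(\gamma)$ from above we need two further estimates for $X$.

\begin{lemma}\label{L:5.2}
We have $\|X\|_{\HS}^2\le C(1+e^{2\Lambda}\mathcal A)$.
\end{lemma}

\begin{proof}
Let $F_{jl}$ be the matrix of $F$ in the Fourier basis. By (\ref{E:4.2}),
\[
\|X\|_{\HS}^2=\pi^{-2}\sum_{j,l}|j|\,|l|\,|F_{jl}|^2\le C\|\nabla F\|^2_{L^2(\T^2)} .
\]
By symmetry, it suffices to estimate $\partial_s\Phi$. For $u=s-t\in(-\pi,\pi)$ we put $v=(\gamma(s)-\gamma(t))/u$. Then $\Phi=-\ln|v|$ and $\partial_sv=(\gamma'(s)-v)/u$, so that
\[
|\partial_s\Phi|\le e^\Lambda\,\frac{|\gamma'(s)-v|}{|u|}.
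\]
We write $\gamma=\sum c_ne^{ins}$ and $w(y)=(1-e^{-iy})/iy$. An inspection at $y=0$ and at infinity shows that $|1-w(y)|^2\le C(1-|w(y)|^2)$ for real $y$. For fixed $u$, Parseval's identity then gives
\begin{align*}
\int_\T|\gamma'(s)-v|^2ds&=2\pi\sum_nn^2|c_n|^2|1-w(nu)|^2\\
&\le C\int_\T(1-|v|^2)\,ds\le2C\int_\T\Phi(s,s-u)\,ds .
\end{align*}
Dividing by $u^2$ and integrating over $u$ completes the proof.
\end{proof}

\begin{lemma}\label{L:5.3}
There is a constant $c>0$, depending only on $N$ and an upper bound for $\Lambda$, such that $1+X\ge c$.
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $N$ and $\Lambda$. By (\ref{E:3.2}), we must show that
\begin{equation}\label{E:5.3}
\|f\|_{\dot H^{-1/2}(\T)}\le C\|\mu_f\|_{\dot H^{-N/2}(\R^N)}
\end{equation}
for $f$ of mean zero. We argue by duality, using a Whitney type extension as in \cite{JoW}. Let $g\in C^\infty(\T)$ have mean zero.

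For $j\ge0$ we divide $\T$ into $2^j$ arcs $J$ of length $r_j=2\pi2^{-j}$, with midpoints $s_J$. Let $g_J$ be the mean of $g$ on $J$. We fix a smooth function $\psi\geq0$ on $\R^N$ that equals $1$ on the unit ball and is supported in the ball of radius $2$, and we put $\psi_J(x)=\psi((x-\gamma(s_J))/r_j)$. On the set $V_j=\{x:\dist(x,\gamma)<r_j/2\}$ we have $1\le\sum_J\psi_J\le C$, where the upper bound comes from the chord-arc condition. On $V_j$ we define
\[
U_j=\sum_Jg_J\psi_J\Big/\sum_J\psi_J .
\]
Then $U_0=0$, and $U_j\circ\gamma\to g$ uniformly. We choose $\chi_j\in C_c^\infty(V_j)$ equal to $1$ on $\gamma$ with $|\partial^\alpha\chi_j|\le C_\alpha r_j^{-|\alpha|}$, and we put $u_j=\chi_j(U_j-U_{j-1})$ for $j\ge1$.

The balls $B(\gamma(s_J),r_j)$ cover $V_j$. On such a ball, $U_j$ and $U_{j-1}$ involve only arcs contained in a concentric arc $J^*$ of length $Cr_j$, again by the chord-arc condition. Subtracting $g_J$ from both functions, we obtain on this ball
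\[
|\partial^\alpha u_j|\le Cr_j^{-|\alpha|}\,o_J\quad(|\alpha|\le N),\qquad o_J^2=r_j^{-2}\iint_{J^*\times J^*}|g(s)-g(t)|^2\,ds\,dt .
\]
Let $a_j^2$ be the sum of $o_J^2$ over the arcs of length $r_j$. Then
\[
\sum_ja_j^2\le C\iint\frac{|g(s)-g(t)|^2}{\varrho^2}\,ds\,dt\le C\|g\|^2_{\dot H^{1/2}},
\]
and
\[
\|u_j\|_{L^2}\le Cr_j^{N/2}a_j,\qquad\|u_j\|_{\dot H^N}\le Cr_j^{-N/2}a_j .
\]
For $i\le j$ it follows that
\[
|\langle u_i,u_j\rangle_{\dot H^{N/2}}|\le\|u_i\|_{\dot H^N}\|u_j\|_{L^2}\le C\,2^{-(j-i)N/2}a_ia_j .
\]
Hence $\|u_1+\dots+u_n\|_{\dot H^{N/2}}\le C\|g\|_{\dot H^{1/2}}$ for every $n$. This sum equals $U_n$ on $\gamma$, so
\[
\Big|\int_\T fg\,ds\Big|=\lim_{n\to\infty}\Big|\int(u_1+\dots+u_n)\,d\mu_f\Big|\le C\|\mu_f\|_{\dot H^{-N/2}}\|g\|_{\dot H^{1/2}} .
\]
Taking the supremum over $g$ proves (\ref{E:5.3}).
\end{proof}

Suppose now that $I(\gamma)$ is bounded. Then $\mathcal A$ is bounded by (\ref{E:5.2}), $\Lambda$ is bounded by Lemma \ref{L:5.1}, and $E(\gamma)$ is bounded by (\ref{E:5.1}).

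Conversely, suppose that $E(\gamma)$ is bounded. Then $\mathcal A$ and $\Lambda$ are bounded by (\ref{E:5.1}) and Lemma \ref{L:5.1}. The first term in (\ref{E:4.3}) is bounded by (\ref{E:5.2}). For $1+x\ge c$ we have $h(x)\le C_cx^2$, so the second term is bounded by Lemmas \ref{L:5.2} and \ref{L:5.3}.

Finally, we recall from \cite{FHW} that a knot in $\R^3$ has crossing number at most $(E(\gamma)-4)/2\pi$. These facts prove the following result.

\begin{theorem}\label{T:5.4}
Let $N\ge2$. The functional $I$ is bounded on a family of curves in $\R^N$ if and only if the M\"obius energy is bounded on that family. Such a family is uniformly chord-arc. For $N=3$ and any $M>0$, the curves with $I(\gamma)\le M$ represent only finitely many knot types.
\end{theorem}

\end{document}
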